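\documentclass[english]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsthm,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{fact}[thm]{Fact}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{problem}[thm]{Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sk}{\mathcal{S}_k}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\On}{\operatorname{On}}

\begin{document}

\title{\textbf{Lipschitz superpositions and a converse to Vitushkin's theorem}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $2\le k<n$. By Vitushkin's theorem, in the form given to it by Kolmogorov, for every $s<n/k$ some function of $n$ variables with smoothness $s$ is not a superposition of Lipschitz functions of $k$ variables. We prove the converse: every function with smoothness $s>n/k$ is such a superposition. We also show that this fails in the H\"older--Zygmund class of order exactly $n/k$. As an application we find the exact threshold for the Lipschitz form of Hilbert's thirteenth problem: all $C^{1,\theta}$ functions of three variables are superpositions of Lipschitz functions of two variables if and only if $\theta>1/2$.
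\end{abstract}

\section{Introduction}

\subsubsection*{Superpositions and smoothness}

Let $I=[0,1]$. Denote by $\Sk$ the smallest class of functions on $I^n$ which contains the coordinates, and which contains $G(u_1,\dots,u_k)$ whenever $u_1,\dots,u_k\in\Sk$ and $G:\R^k\to\R$ is Lipschitz. Its members are the \emph{superpositions of Lipschitz functions of $k$ variables}. Denote by $\CC^s$ the H\"older--Zygmund class of order $s$ on $I^n$ (Definition \ref{def:C}).

In his thirteenth problem Hilbert [1] expected that some functions of three variables are not superpositions of continuous functions of two variables. Arnold [2] and Kolmogorov [3] showed that every continuous function on a cube is such a superposition. If the components are required to be regular, there is an obstruction. Vitushkin [4] proved that when $n/s>k/r$ and $r\ge1$, some function of $n$ variables with smoothness $s$ is not a superposition of functions of $k$ variables with smoothness $r$. Kolmogorov's proof by metric entropy applies to Lipschitz components as well, and gives $\CC^s\not\subset\Sk$ for $s<n/k$ (see [5], [6] and the survey [7]).

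In this paper we show that the exponent given by the entropy count is the correct one:

\begin{thm}\label{thm:main}
Let $2\le k<n$ and $s>0$. Then $\CC^s\subset\Sk$ if and only if $s>n/k$.
\end{thm}

The representation is an exact identity on the whole cube, and the number of its components depends only on $n$, $k$ and $s$.

\subsubsection*{Regularity in Kolmogorov's formula}

The closest earlier results concern the formula $f(x)=\sum_q g_q\big(\sum_p\psi_{pq}(x_p)\big)$ of [3]. Fridman [8] proved that the inner functions $\psi_{pq}$ can be Lipschitz (see also Kahane [9]), while by the work of Vitushkin and Henkin [10] they cannot be $C^1$. In these positive results the outer functions $g_q$ are only continuous. Schmidt-Hieber [11] transferred H\"older regularity from $f$ to the outer function, using discontinuous inner functions. Lai and Shen [12] studied the dense class of functions whose outer function is Lipschitz. We know of no published converse to Vitushkin's theorem.

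Our proof uses three known ideas. From [3] we take inner functions which are almost constant on small cells and whose values identify the cell. As in [8] and [9], the inner functions trace a curve of finite length. Storing the digits of local Taylor coefficients in a table is a common device in approximation by neural networks, see for example [13].

The difficulty is that a continuous function which points to one entry of a table must pass through wrong entries on its way to the next. In [3] the resulting errors are outvoted, which gains only a constant factor at each scale. This is too little for Lipschitz outer functions. We cancel the wrong entries by finite differences of high order, whose steps are auxiliary Lipschitz functions that we call switches (section 4). What remains is a very smooth function of superpositions already constructed, and we remove it by iteration (section 5). The critical exponent is treated in section 3.

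\section{Preliminaries}

Fix $2\le k<n$. We write $|\cdot|$ for the maximum norm on $\R^d$ and $|\cdot|_1$ for the sum norm. The supremum norm of a function $g$ is $\|g\|$, and $\|\nabla^r g\|$ is the largest supremum norm of a partial derivative of order $r$. The letter $C$ denotes constants which may change from line to line.

Every member of $\Sk$ is Lipschitz. Since $k\ge2$, the class $\Sk$ is a vector space and is closed under Lipschitz functions of one or two variables.

\begin{defn}\label{def:C}
A function $f$ on $I^n$ belongs to $\CC^s$ if $f=\sum_{m\ge0}f_m$ on $I^n$, where $f_m\in C^\infty(\R^n)$ and $\|\nabla^r f_m\|\le C_r2^{m(r-s)}$ for all $m,r\ge0$.
\end{defn}

This is the Littlewood--Paley description of the H\"older--Zygmund class [14]. If $s$ is not an integer then $\CC^s=C^{\lfloor s\rfloor,\,s-\lfloor s\rfloor}(I^n)$. If $s$ is an integer then $\CC^s\supset C^s(I^n)$.

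We use the following standard facts. For the first see [15], for the second see [16]. The third follows from Taylor's formula and the equivalence of norms on a space of polynomials.

\begin{fact}\label{fct}
\begin{enumerate}
\item A real Lipschitz function on a subset of $\R^k$ extends to $\R^k$ with the same constant. A Lipschitz function on $\R^k$ is differentiable almost everywhere.
\item For all $d,E\ge1$ there is a finite set $\mathcal L\subset\Z^d\setminus\{0\}$ such that every polynomial $\Pi$ of degree less than $E$ on $\R^d$ can be written as
\[
\Pi(\xi)=\sum_{\ell\in\mathcal L}\ \sum_{0\le\nu<E}a_{\ell,\nu}(\ell\cdot\xi)^\nu,\qquad |a_{\ell,\nu}|\le C\sup_{|\xi|\le1}|\Pi(\xi)|.
\]
\item If $g\in C^{K+1}(\R^d)$, $r\le K$ and $\delta>0$, then
\[
|\nabla^rg(z)|\le C\delta^{-r}\Big(\sup_{|z'-z|\le\delta}|g(z')|+\delta^{K+1}\|\nabla^{K+1}g\|\Big),
\]
where $C$ depends only on $d$ and $K$.
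\end{enumerate}
\end{fact}

The exponent $n/k$ enters our construction through the next lemma.

\begin{lem}\label{lem:dio}
There is $c_0=c_0(n,k)>0$ such that for every integer $N\ge1$ there are $\lambda_1,\dots,\lambda_n\in[0,1]^k$ with
\[
\Big|\sum_p m_p\lambda_p\Big|\ge c_0N^{1-n/k}\qquad\text{for all } m\in\Z^n,\ 0<|m|\le N.
\]
\end{lem}

\begin{proof}
Choose the $\lambda_p$ independently and uniformly. For a fixed $m\ne0$, the probability that $|\sum m_p\lambda_p|<\tau$ is at most $(2\tau/|m|)^k$. Since $n>k$, the sum of these probabilities over $0<|m|\le N$ is at most $C\tau^kN^{n-k}$. This is less than $1$ for $\tau=c_0N^{1-n/k}$ with $c_0$ small.
\end{proof}

\section{The critical exponent -- A counterexample}

In this section we prove that $\CC^{n/k}\not\subset\Sk$, which gives the ``only if'' part of Theorem \ref{thm:main}. At this exponent the two entropies have the same order. We gain an arbitrarily large constant factor from the fact that a fixed Lipschitz function is nearly affine on most small cubes.

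\begin{lem}\label{lem:record}
Let $\Lambda\ge1$ and $V=[-\Lambda,\Lambda]^k$. There is $C=C(k,\Lambda)$ with the following property. For every integer $R\ge2$ and all sufficiently small $\varepsilon>0$ there is a family of at most $\exp(C\varepsilon^{-k}/R)$ subsets of $C(V)$, each of diameter at most $C\varepsilon$, such that for every $\Lambda$-Lipschitz $G:\R^k\to[-\Lambda,\Lambda]$ the restriction $G|_V$ lies in one of them whenever $\varepsilon<\varepsilon_0(G,R)$.
\end{lem}

\begin{proof}
Assume $R\varepsilon\le1$ and consider the closed cubes of the grid $R\varepsilon\Z^k$ which meet $V$. There are at most $C(R\varepsilon)^{-k}$ of them. Call a cube \emph{good} if $G$ is within $\varepsilon$ of an affine function on it, and \emph{bad} otherwise. If $G$ is differentiable at a point, then for small $\varepsilon$ every cube containing that point is good. By Fact \ref{fct}(1) and dominated convergence, the total volume of the bad cubes is at most $1/R$ for $\varepsilon<\varepsilon_0(G,R)$.

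When this volume bound holds, define the \emph{record} of $G$ to be the list of bad cubes together with the values of $\lfloor G/\varepsilon\rfloor$ at the vertices of all the cubes and at the points of $\varepsilon\Z^k$ in the bad cubes. There are at most $C/\varepsilon$ possible values at the first vertex, and at most $CR$ at a vertex adjacent to one already recorded. The bad cubes contain at most $C\varepsilon^{-k}/R$ points of $\varepsilon\Z^k$, and there are at most $C$ possible values at such a point once a neighbour has been recorded. Hence the logarithm of the number of records is at most
\[
C\log(1/\varepsilon)+C(R\varepsilon)^{-k}\log R+C\varepsilon^{-k}/R .
\]
As $k\ge2$, this is at most $C\varepsilon^{-k}/R$ for small $\varepsilon$.

Two functions with the same record differ by at most $(2\Lambda+1)\varepsilon$ on a bad cube. On a good cube their difference is within $2\varepsilon$ of an affine function, which is bounded by $3\varepsilon$ at the vertices. So they differ there by at most $5\varepsilon$.
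\end{proof}

\begin{thm}\label{thm:critical}
There is a function in $\CC^{n/k}$ which does not belong to $\Sk$.
\end{thm}

\begin{proof}
Let $s=n/k$. Take a smooth $\varphi$, supported in $(0,1)^n$ and equal to $1$ at the centre, and put
\[
f(x)=\sum_{m\ge0}2^{-ms}\sum_{c\in\{0,\dots,2^m-1\}^n}\pm\,\varphi(2^mx-c)
\]
with independent uniform signs. Every such $f$ is in $\CC^s$.

Fix a ball of radius $2^{-ms}/2$ in $C(I^n)$, and condition on the signs of all levels other than $m$. Evaluation at the centres of the cubes of level $m$ shows that at most one choice of the remaining signs puts $f$ in the ball. So the ball has probability at most $2^{-2^{mn}}$.

A member of $\Sk$ is the last term of a finite list which starts with the coordinates, and in which each later term is a Lipschitz function $G_i$ of $k$ earlier terms. Its \emph{type} consists of the pattern of substitutions and an integer $\Lambda$ which bounds the length of the list, the Lipschitz constants of the $G_i$ and the absolute values of all the terms. By truncation we may assume $\|G_i\|\le\Lambda$. There are countably many types, so it suffices to show that almost surely $f$ is not of a given type.

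If two lists of this type have corresponding components within $C\varepsilon$ of each other on $V$, then their last terms are within $C_1\varepsilon$, where $C_1$ depends only on $k$ and $\Lambda$. Apply Lemma \ref{lem:record} with $\varepsilon=2^{-ms}/(2C_1)$, so that $\varepsilon^{-k}=(2C_1)^k2^{mn}$, and with $R$ large in terms of $k$ and $\Lambda$. For each large $m$ we obtain at most $2^{2^{mn}/2}$ balls of radius $2^{-ms}/2$, and every superposition of the given type lies in their union for all sufficiently large $m$. The union has probability at most $2^{-2^{mn}/2}$. By the Borel--Cantelli lemma, almost surely $f$ lies in it for only finitely many $m$.
\end{proof}

\section{Switches and tables}

In this section we construct the inner functions and the outer functions of a single scale. Fix $\sigma>n/k$, put
\[
\alpha=\min\{(\sigma-n/k)/3,\ 1/4\},
\]
and fix an integer $A\ge2/\alpha$. Let $N_1$ be a large power of $2$. For $j\ge1$ put
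\[
N_{j+1}=N_j^A,\qquad P_j=N_j^{-\sigma},\qquad Q_j=N_j^{-2\alpha},\qquad \eta_j=N_{j+1}^{-\alpha}=N_j^{-A\alpha}.
\]
Thus $P_j\le1/N_j\le Q_j$ and $Q_{j+1}=\eta_j^2$. We are also given numbers $0<h_j\le P_j/4$. We write $\langle a\rangle_j$ for the distance from $a$ to $P_j\Z$. In this section the constants, and the required size of $N_1$, do not depend on $j$ or on the numbers $h_j$. The constants do not depend on $N_1$ either.

We start with one variable. A point of $(\R\times\R^k)^3$ consists of three \emph{blocks} $(y_i,w_i)$, indexed by $i\in\Z/3$. The $y_i$ will be the switches, and the $w_i$ will identify the cells.

\begin{lem}\label{lem:path}
Let $v_j\in\R^k$ satisfy $|v_j|\le Q_j/N_j$. If $N_1$ is large, there are $7$-Lipschitz paths
\[
\Gamma_j=(y^j_i,w^j_i)_{i\in\Z/3}:I\to(\R\times\R^k)^3\qquad(j\ge0)
\]
with $\|\Gamma_j-\Gamma_{j-1}\|\le16Q_j$, and points $\rho^j_i(c)\in cv_j+Q_j\Z^k$ for $c=0,\dots,N_j$, such that the following holds for all $j\ge1$ and $t\in I$. Congruences are modulo $P_j$.
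\begin{enumerate}
\item One of the numbers $y^j_i(t)$ is congruent to $0$ and another is congruent to $h_j$.
\item For each $i\in\Z/3$ at least one of the following holds:
\begin{enumerate}
\item $y^j_{i+1}(t)\equiv0$ or $y^j_{i+2}(t)\equiv h_j$;
\item $y^j_{i+1}(t)$ and $y^j_{i+2}(t)$ lie in $[0,h_j]+P_j\Z$, and $w^j_{i+1}(t)=\rho^j_{i+1}(c)$ for some $c$ with $|N_jt-c|\le1$.
\end{enumerate}
\end{enumerate}
\end{lem}

\begin{proof}
Put $\theta_0=1$ and $\theta_j=2^{-j-3}/N_j$. If $N_1$ is large, then for all $j\ge1$ the number $\theta_{j-1}$ is a multiple of $1/N_j$, and
\begin{equation}\label{eq:small}
h_j,\,|v_j|\le\theta_j,\qquad N_jP_j\le2^{-j},\qquad Q_j+Q_j/\theta_{j-1}\le2^{-j}.
\end{equation}
Here we use $\sigma>1$, and $Q_j\le N_{j-1}^{-4}$ for $j\ge2$.

Together with $\Gamma_j$ we construct a division of $I$ into \emph{segments}, whose endpoints are multiples of $\theta_j$. Each segment has a label $a\in\Z/3$. On it $\Gamma_j$ is affine and only block $a$ may vary. We start with $\Gamma_0=0$ and a single segment with any label. Suppose that $\Gamma_{j-1}$ is given, and omit the index $j$ from the notation.

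Each \emph{cell} $[c/N,(c+1)/N]$ lies in one segment of $\Gamma_{j-1}$. Let $a(c)$ be its label, and put $a(N)=a(N-1)$. Let $\bar y_i(c)$ be $y_i^{j-1}(c/N)$ rounded down to $P\Z$. Round $w_i^{j-1}$ down to $Q\Z^k$ at the endpoints of the segments, interpolate affinely on each segment, and let $\bar w_i(c)$ be the resulting value at $c/N$. Put
\[
\rho_i(c)=\bar w_i(c)+cv,
\]
and call this point \emph{regular} if $\bar w_i(c)\in Q\Z^k$. Notice that:
\begin{itemize}
\item If $i\ne a(c)$, then $\bar y_i(c)=\bar y_i(c+1)$ and $\bar w_i(c)=\bar w_i(c+1)$, and both $\rho_i(c)$ and $\rho_i(c+1)$ are regular.
\item If $a(c+1)\ne a(c)$, then all three points $\rho_i(c+1)$ are regular.
\end{itemize}

While traversing cell $c$, we say that $w_i$ is \emph{ready} if it equals a regular point among $\rho_i(c),\rho_i(c+1)$. We say that the path is in \emph{mode $i$} if $y_{i+1}\equiv h$, $y_{i+2}\equiv0$ and $w_{i+1}$ is ready. In mode $i$ condition (1) holds, (2b) holds for $i$, and (2a) holds for $i+1$ and $i+2$. So block $i$ may move freely in this mode.

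Suppose that $y_l=\bar y_l(c+1)+h\delta_l$ with $\delta_l\in\{0,1\}$ for all $l$, and that $w_{i+1}$ and $w_{i+2}$ are ready. Then we can pass from mode $i$ to mode $i+1$ in two moves: first move $\delta_i$ to $0$, then move $\delta_{i+2}$ to $1$. The first move takes place in mode $i$. During the second we have $y_i\equiv0$ and $y_{i+1}\equiv h$, so (1) holds, (2a) holds for $i+2$, and (2b) holds for $i$ and $i+1$. In the same way we can pass from mode $i+1$ to mode $i$, by moving $\delta_{i+1}$ to $1$ and then $\delta_{i+2}$ to $0$.

We arrange that at time $c/N$ the path is in mode $a=a(c)$ and
\[
y_i=\bar y_i(c)+h\delta_i,\quad\delta_i\in\{0,1\},\qquad w_i=\rho_i(c)\qquad(i\in\Z/3).
\]
For $c=0$ choose any such position. Cell $c$ is then traversed as follows.
\begin{enumerate}
\item[(i)] Move block $a$ to $(\bar y_a(c+1)+h\delta_a,\ \rho_a(c+1))$, in time $1/N-6\theta$.
\item[(ii)] Move $w_{a+2}$ to $\rho_{a+2}(c+1)$, in time $\theta$. The path stays in mode $a$.
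\item[(iii)] Pass to mode $a+1$, in two moves of duration $\theta$.
\item[(iv)] Move $w_{a+1}$ to $\rho_{a+1}(c+1)$, in time $\theta$.
\item[(v)] Pass to mode $a(c+1)$, in two (possibly trivial) moves of duration $\theta$.
\end{enumerate}
Step (iii) is allowed since $w_{a+1}$ and $w_{a+2}$ are ready. The same is true of step (v) if $a(c+1)=a$, and otherwise all three $w_i$ are ready. Each move is affine and is a segment of $\Gamma_j$. This gives (1) and (2). Only regular points are used in (2b), so for the statement of the lemma we may replace each of the other points $\rho_i(c)$ by $cv$.

Let $\Lambda_j$ be the Lipschitz constant of $\Gamma_j$. By (\ref{eq:small}), the moves (ii)--(v) have speed at most $1$. The displacement in (i) is at most
\[
\Lambda_{j-1}/N+\max\{P,\ Q/(N\theta_{j-1})+|v|\}\le(\Lambda_{j-1}+2^{-j})/N,
\]
and its duration is at least $(1-2^{-j})/N$. Hence
\[
\Lambda_j\le\max\Big\{1,\ \frac{\Lambda_{j-1}+2^{-j}}{1-2^{-j}}\Big\},\qquad\text{so}\qquad \Lambda_j\le2\prod_{l\ge1}(1-2^{-l})^{-1}<7 .
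\]
Finally, $|\Gamma_j-\Gamma_{j-1}|\le2Q$ at the points $c/N$, and therefore $\|\Gamma_j-\Gamma_{j-1}\|\le2Q+14/N\le16Q$.
\end{proof}

We now pass to $n$ variables. The coordinates of $y\in\R^{3n}$ are written $y_{p,i}$, with $1\le p\le n$ and $i\in\Z/3$. The letter $\iota$ ranges over $(\Z/3)^n$. Part (3) of the next lemma stores arbitrary data, at all scales at once, in a single member of $\Sk$.

\begin{lem}\label{lem:code}
If $N_1$ is large, there is a $7$-Lipschitz map $Y:I^n\to\R^{3n}$, with $Y_{p,i}$ depending only on $x_p$, with the following property. To every $j\ge1$ and $x\in I^n$ one can attach a set $\On_j(x)\subset(\Z/3)^n$, and to every $\iota\in\On_j(x)$ a point $c_j(x,\iota)\in\{0,\dots,N_j\}^n$ with $|N_jx-c_j(x,\iota)|\le1$, such that:
\begin{enumerate}
\item For every $p$ there are $i,i'$ with $\langle Y_{p,i}(x)\rangle_j\le\eta_j$ and $\langle Y_{p,i'}(x)-h_j\rangle_j\le\eta_j$.
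\item If $\iota\in\On_j(x)$, then $Y_{p,\iota_p+1}(x)$ and $Y_{p,\iota_p+2}(x)$ are within $\eta_j$ of $[0,h_j]+P_j\Z$ for all $p$. If $\iota\notin\On_j(x)$, then for some $p$ we have $\langle Y_{p,\iota_p+1}(x)\rangle_j\le\eta_j$ or $\langle Y_{p,\iota_p+2}(x)-h_j\rangle_j\le\eta_j$.
\item For every $\iota$ and all real numbers $d_j(c)$, where $j\ge1$ and $c\in\{0,\dots,N_j\}^n$, there is a $7n$-Lipschitz function $D\in\Sk$ such that
\[
\big\langle D(x)-d_j(c_j(x,\iota))\big\rangle_j\le\eta_j\qquad\text{whenever }\iota\in\On_j(x).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $\lambda_{j,1},\dots,\lambda_{j,n}$ be given by Lemma \ref{lem:dio} for $N_j$. For each $p$ apply Lemma \ref{lem:path} with $v_j=Q_j\lambda_{j,p}/(2nN_j)$, and attach an index $p$ to the resulting objects. The paths $\Gamma_{p,j}$ converge to a $7$-Lipschitz path $\Gamma_p=(y_{p,i},w_{p,i})_i$, and
\[
\|\Gamma_p-\Gamma_{p,j}\|\le32Q_{j+1}=32\eta_j^2\le\eta_j .
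\]
Put $Y_{p,i}(x)=y_{p,i}(x_p)$. Let $\On_j(x)$ consist of those $\iota$ such that for every $p$ condition (2b) of Lemma \ref{lem:path} holds for $\Gamma_{p,j}$ with $t=x_p$ and $i=\iota_p$. Let $c_j(x,\iota)$ be a corresponding tuple of integers. Then (1) and (2) follow from Lemma \ref{lem:path}.

For (3), define
\[
W(x)=\sum_pw_{p,\iota_p+1}(x_p)\in\R^k,\qquad W_j(c)=\sum_p\rho^j_{p,\iota_p+1}(c_p)\in\R^k .
\]
If $c\ne c'$, then $W_j(c)-W_j(c')$ is congruent modulo $Q_j\Z^k$ to
\[
\frac{Q_j}{2nN_j}\sum_p(c_p-c_p')\lambda_{j,p}.
\]
The norm of this vector lies between $c_0Q_jN_j^{-n/k}/(2n)$ and $Q_j/2$. Hence
\[
|W_j(c)-W_j(c')|\ge c_0Q_jN_j^{-n/k}/(2n).
\]
It follows that every function from the set of points $W_j(c)$ to $[0,P_j]$ has Lipschitz constant at most
\[
(2n/c_0)N_j^{-\sigma+2\alpha+n/k}\le(2n/c_0)N_j^{-\alpha}\le2^{-j}.
\]
By Fact \ref{fct}(1) and truncation, we can choose successively $2^{-j}$-Lipschitz functions $G_j:\R^k\to[0,P_j]$ such that
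\[
\sum_{l\le j}G_l(W_j(c))\equiv d_j(c)\pmod{P_j}\qquad\text{for all }c.
\]
The sum $G=\sum_jG_j$ is $1$-Lipschitz, and $D=G\circ W$ belongs to $\Sk$. If $\iota\in\On_j(x)$ and $c=c_j(x,\iota)$, then $|W(x)-W_j(c)|\le32n\eta_j^2$. Therefore
\[
\langle D(x)-d_j(c)\rangle_j\le32n\eta_j^2+\sum_{l>j}P_l\le(32n+2)\eta_j^2\le\eta_j.\qedhere
\]
\end{proof}

When $\iota\notin\On_j(x)$ we have no control of $D(x)$ modulo $P_j$. The following lemma builds, from functions of two variables, a table which reads $D$ when $\iota\in\On_j(x)$ and almost vanishes otherwise. It is important that its conclusions hold on a neighbourhood of $Y(x)$.

\begin{lem}\label{lem:table}
Let $L\ge1$ be an integer. There are a positive integer $B$, a finite set $\mathcal M\subset\Z^{3n}$ and constants $C,C_a$, depending only on $n$ and $L$ (and on $a$), with the following property. Suppose that
\[
h_j=\frac{P_j}{4Bq_j}\quad\text{with $q_j$ a positive integer},\qquad \eta_j\le h_j^2,
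\]
and let $Y$ be as in Lemma \ref{lem:code}. Then there are functions $\omega_{j,\iota}:\R^{3n}\to[-C,C]$ such that:
\begin{enumerate}
\item If $|y-Y(x)|\le\eta_j$, then $\big|\sum_{\iota\in\On_j(x)}\omega_{j,\iota}(y)-1\big|\le C\eta_j^L$.
\item For all $j,\iota$ and all functions $R_0,\dots,R_{q_j-1}$ on $\R$ with bounded derivatives of all orders $b\ge0$, there is a function
\[
T(u,y,t)=\sum_{m\in\mathcal M}g_m(u+m\cdot y,\ t),
\]
where the $g_m$ are smooth on $\R^2$ and $\|\partial_1^a\partial_2^bg_m\|\le C_ah_j^{-a}\max_d\|R_d^{(b)}\|$ for all $a,b\ge0$, such that for $|y-Y(x)|\le\eta_j$ and all $u,t$:
\begin{enumerate}
\item if $\iota\in\On_j(x)$ and $\langle u-4Bh_jd\rangle_j\le2\eta_j$, then $T(u,y,t)=\omega_{j,\iota}(y)R_d(t)$;
\item if $\iota\notin\On_j(x)$, then $|T(u,y,t)|\le C\eta_j^L\max_d\|R_d\|$.
\end{enumerate}
\end{enumerate}
\end{lem}

We call $T$ the \emph{table} of level $j$ and index $\iota$ with entries $R_d$, and we call the $g_m$ its \emph{outer functions}.

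\begin{proof}
We omit $j$ from $P_j,h_j,q_j,\eta_j$. Note that $2\eta\le h$ and $(\eta/h)^{2L}\le\eta^L$. Let $\pi(z)$ be the multiple of $\int_0^z(t(1-t))^{2L-1}dt$ with $\pi(1)=1$. The polynomials $\pi(z)$ and $1-\pi(1+z)$ are divisible by $z^{2L}$. So in the expansion
\[
\Omega(z_1,\dots,z_{2n})=\prod_{p=1}^n\pi(z_p)\big(1-\pi(1+z_{n+p})\big)=\sum_\beta a_\beta z^\beta
\]
every exponent $\beta_l$ is at least $2L$. Put $B=2\deg\Omega+1$.

(1) Let $\tilde\pi$ be the $P$-periodic function equal to $\pi(t/h)$ for $t\in[-h,2h]$ and to $0$ on the rest of the period. Define
\[
\omega_{j,\iota}(y)=\prod_p\tilde\pi(y_{p,\iota_p+1})\big(1-\tilde\pi(y_{p,\iota_p+2})\big).
\]
For any three numbers $t_i$, $i\in\Z/3$, we have
\[
\sum_it_{i+1}(1-t_{i+2})=1-\prod_it_i-\prod_i(1-t_i).
\]
Apply this to $t_i=\tilde\pi(y_{p,i})$. By Lemma \ref{lem:code}(1), both products on the right are $O(\eta^L)$. Multiplying over $p$ we get $\sum_\iota\omega_{j,\iota}(y)=1+O(\eta^L)$. By Lemma \ref{lem:code}(2), the terms with $\iota\notin\On_j(x)$ are $O(\eta^L)$.

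(2) For each $\beta$ choose a smooth $\psi_\beta$, supported in $(-2B,2B)$ and equal to $t^{|\beta|_1}/|\beta|_1!$ on $[-B,B]$. Put
\[
\Phi_\beta(u,t)=\sum_{d\in\Z}\psi_\beta(u/h-4Bd)\,R_{d\bmod q}(t).
\]
The terms have disjoint supports, and $\Phi_\beta$ is $P$-periodic in $u$. Write $\Delta_\zeta\Phi(u,t)=\Phi(u+\zeta,t)-\Phi(u,t)$ and define
\[
T(u,y,t)=\sum_\beta a_\beta\,\Delta_{\zeta_1}^{\beta_1}\cdots\Delta_{\zeta_{2n}}^{\beta_{2n}}\Phi_\beta(u,t),\qquad
\zeta_p=y_{p,\iota_p+1},\quad\zeta_{n+p}=y_{p,\iota_p+2}-h .
\]
Expand the differences and absorb the shifts by multiples of $h$ into the functions. This gives the required form of $T$ and the bounds on the $g_m$. By periodicity, in computing $T$ we may replace each $\zeta_l$ by any $\zeta_l'$ congruent to it modulo $P$.

In case (a), Lemma \ref{lem:code}(2) lets us take $\zeta'_p\in[-h,2h]$ and $\zeta'_{n+p}\in[-2h,h]$. We may also assume $|u-4Bhd|\le h$. Then $\Phi_\beta$ is evaluated only at points $u'$ with $|u'-4Bhd|\le Bh$, where it is a polynomial in $u'$ of degree at most $|\beta|_1$, with top coefficient $h^{-|\beta|_1}R_d(t)/|\beta|_1!$. Its iterated difference is thus $(\zeta'/h)^\beta R_d(t)$. Hence
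\[
T(u,y,t)=\Omega(\zeta'/h)R_d(t)=\omega_{j,\iota}(y)R_d(t).
\]

In case (b) we can take $|\zeta'_l|\le2\eta$ for some $l$. Every term of $T$ contains the operator $\Delta_{\zeta'_l}^{2L}$, and
\[
\|\Delta_{\zeta'_l}^{2L}\Phi_\beta\|\le(2\eta)^{2L}\|\partial_u^{2L}\Phi_\beta\|\le C(\eta/h)^{2L}\max_d\|R_d\|.
\]
Each of the remaining differences at most doubles the supremum norm.
\end{proof}

\section{Main Theorem}

We first show that $\Sk$ is closed under sufficiently smooth functions of any number of variables. The order of smoothness does not depend on that number, and this is what will let us absorb the errors in the proof of the main theorem.

\begin{lem}\label{lem:closure}
Let $K=48(n+1)(2n+1)$. If the components of $X:I^n\to\R^M$ belong to $\Sk$ and $H\in C^K(\R^M)$, then $H\circ X\in\Sk$.
\end{lem}

\begin{proof}
After a cutoff and a rescaling we may assume $\|H\|,\|\nabla^KH\|\le1$. Put $\gamma=2n+1$ and use section 4 with
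\[
\sigma=n,\qquad\alpha=1/4,\qquad A=8\gamma,\qquad L=K,\qquad q_j=(N_j+1)^n .
\]
Then $K=3A(\gamma+1)$. For large $N_1$ we have $N_j^{-\gamma}\le h_j\le1/N_j$, and so $\eta_j=N_j^{-2\gamma}\le h_j^2$.

Identify $\{0,\dots,N_j\}^n$ with $\{0,\dots,q_j-1\}$. For each $\iota$ let $D_\iota$ be given by Lemma \ref{lem:code}(3), where $d_j(c)$ is $4Bh_j$ times the number of $c$. Put
\[
Z=(X,\ Y,\ (D_\iota)_\iota):I^n\to\R^{M'} .
\]
We denote the last two groups of coordinates of $z\in\R^{M'}$ by $y$ and $(u_\iota)_\iota$, and regard $H$ as a function of $z$. The map $Z$ is $\Lambda$-Lipschitz for some $\Lambda$ independent of $N_1$. All the constants below are independent of $j$ and $N_1$.

Let $U_j$ be the closed $\eta_j$-neighbourhood of $Z(I^n)$, and put $U_0=\R^{M'}$ and $N_0=1$. Starting from $e_0=H$, we construct functions $e_j=e_{j-1}-F_j\in C^K(\R^{M'})$ with
\begin{equation}\label{eq:ind}
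|e_j|\le N_j^{-K/3}\ \text{ on }U_j,\qquad\|\nabla^Ke_j\|\le N_j^{\gamma K+1}.
\end{equation}

Suppose that $e_{j-1}$ is given and write $N=N_j$. For $c\in\{0,\dots,N\}^n$ let $V_c$ be the closed ball of radius $(\Lambda+1)/N$ around $z_c=Z(c/N)$. It lies in $U_{j-1}$, because $\eta_{j-1}=N^{-1/4}$ for $j\ge2$. Let $\Pi_c$ be the Taylor polynomial of $e_{j-1}$ of order $K-1$ at $z_c$. On $V_c$ we have
\begin{equation}\label{eq:taylor}
|e_{j-1}-\Pi_c|\le CN_{j-1}^{\gamma K+1}N^{-K}\le CN^{-K/2},\qquad\text{and hence}\qquad|\Pi_c|\le CN_{j-1}^{-K/3}.
\end{equation}
Apply Fact \ref{fct}(2) in the variable $\xi=N(z-z_c)$. Multiply the resulting polynomials in $\ell\cdot\xi$ by a fixed cutoff function of $\ell\cdot\xi$ which equals $1$ whenever $|\xi|\le\Lambda+1$. This gives
\[
\Pi_c(z)=\sum_{\ell\in\mathcal L}R_{\ell,c}(\ell\cdot z)\ \text{ on }V_c,\qquad\|R_{\ell,c}^{(b)}\|\le C_bN_{j-1}^{-K/3}N^b,
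\]
where the finite set $\mathcal L$ does not depend on $j$. Let $T_{j,\iota,\ell}$ be the table of level $j$ and index $\iota$ with entries $(R_{\ell,c})_c$, and let $g_{j,\iota,\ell,m}$ be its outer functions. Define
\[
F_j(z)=\sum_{\iota,\ell}T_{j,\iota,\ell}(u_\iota,\ y,\ \ell\cdot z).
\]

We check (\ref{eq:ind}). Let $|z-Z(x)|\le\eta_j$. If $\iota\in\On_j(x)$ and $c=c_j(x,\iota)$, then $z\in V_c$ and $\langle u_\iota-d_j(c)\rangle_j\le2\eta_j$. By Lemma \ref{lem:table}(2a) and (\ref{eq:taylor}),
\[
\sum_\ell T_{j,\iota,\ell}(u_\iota,y,\ell\cdot z)=\omega_{j,\iota}(y)\Pi_c(z)=\omega_{j,\iota}(y)e_{j-1}(z)+O(N^{-K/2}).
\]
The other indices $\iota$ contribute $O(\eta_j^K)$, by Lemma \ref{lem:table}(2b). Since $z\in U_{j-1}$ we have $|e_{j-1}(z)|\le1$. So Lemma \ref{lem:table}(1) gives, for large $N_1$,
\[
|e_j(z)|\le CN^{-K/2}+C\eta_j^K\le N^{-K/3}.
\]
Also $\|\nabla^KF_j\|\le Ch_j^{-K}\le CN^{\gamma K}$, which gives the second inequality in (\ref{eq:ind}) for large $N_1$.

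For $j\ge2$, the function $g_{j,\iota,\ell,m}$ and its first derivatives are bounded by
\[
CN_{j-1}^{-K/3}h_j^{-1}\le CN_j^{-(\gamma+1)}N_j^{\gamma}=C/N_j .
\]
Hence $g_{\iota,\ell,m}=\sum_jg_{j,\iota,\ell,m}$ is a Lipschitz $C^1$ function on $\R^2$. Since $e_j\to0$ on $Z(I^n)$,
\[
H\circ X=\sum_{\iota,\ell,m}g_{\iota,\ell,m}(D_\iota+m\cdot Y,\ \ell\cdot Z).
\]
The sum is finite, so $H\circ X\in\Sk$.
\end{proof}

Together with Theorem \ref{thm:critical}, the following theorem completes the proof of Theorem \ref{thm:main}.

\begin{thm}\label{thm:converse}
If $s>n/k$, then $\CC^s\subset\Sk$.
\end{thm}

\begin{proof}
We fix the parameters in the following order. Choose $\sigma>n/k$ and $0<\varepsilon<1/2$ with
\begin{equation}\label{eq:eps}
(1-2\varepsilon)s\ge\sigma+2\varepsilon .
\end{equation}
Let $\alpha$ be as in section 4, let $K$ be as in Lemma \ref{lem:closure}, and put $L=K+1$. Choose integers $A$ and $E$ with
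\[
A\alpha\ge(K+2)s,\qquad\varepsilon E\ge A\alpha(K+1).
\]
Let $\mathcal L\subset\Z^n$ be given by Fact \ref{fct}(2) for $E$, and put $J=6\max_{\ell\in\mathcal L}|\ell|_1$. For $0\le\nu<E$ fix a smooth $J$-periodic function $\varphi_\nu$ equal to $t^\nu$ on $[-J/3,J/3]$. Finally, let $\mu_0\ge1/\varepsilon$ be an integer so large that every power of two $N_1\ge2^{\mu_0}$ meets the requirements below. None of these choices depends on the function to be represented.

Let $f=\sum_mf_m\in\CC^s$ be as in Definition \ref{def:C}. From now on the constants may depend on $f$, but not on $j$.

\medskip\noindent\emph{Step 1: Separating the scales.}
Let $m\ge\mu_0$. Choose $j\ge1$ such that the number $m/((1-\varepsilon)A^{j-1})$ lies in $[\mu_0,A\mu_0)$, and round it up to an integer $\mu_1$. Then $\mu=\mu_1A^{j-1}$ satisfies $m\le(1-\varepsilon)\mu\le(1+\varepsilon)m$, and therefore
\[
(1-2\varepsilon)\mu\le m\le(1-\varepsilon)\mu .
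\]
Group the $f_m$ according to the pair $(\mu_1,j)$. There are finitely many values of $\mu_1$, and $\sum_{m<\mu_0}f_m\in\Sk$ by Lemma \ref{lem:closure}. So we may fix $\mu_1$, put $N_1=2^{\mu_1}$, and assume that $f=\sum_{j\ge1}S_j$ with
\begin{equation}\label{eq:band}
\|\nabla^rS_j\|\le C_r\tau_jN_j^{(1-\varepsilon)r}\quad(r\ge0),\qquad\tau_j=N_j^{-(1-2\varepsilon)s}.
\end{equation}

\medskip\noindent\emph{Step 2: Encoding the Taylor coefficients.}
Fix $j$, and write $N=N_j$ and $b=\lceil N^\varepsilon\rceil$. Let $c\in\{0,\dots,N\}^n$. By (\ref{eq:band}), Taylor's formula and Fact \ref{fct}(2), for $x\in\R^n$ with $|Nx-c|\le2$ we have
\[
S_j(x)=\sum_{\ell\in\mathcal L}\ \sum_{0\le\nu<E}a_{\ell,\nu}(c)\big(\ell\cdot(Nx-c)\big)^\nu+O(N^{-\varepsilon E}),\qquad|a_{\ell,\nu}(c)|\le C_*\tau_j ,
\]
with a fixed constant $C_*$. Expand each coefficient in base $b$:
\[
a_{\ell,\nu}(c)=C_*\tau_j\sum_{r=1}^Ea_{\ell,\nu,r}(c)\,b^{-r}+O(b^{-E}),\qquad a_{\ell,\nu,r}(c)\in\{-b,\dots,b\}.
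\]
Let $\kappa$ range over the triples $(\ell,\nu,r)$, and write $\ell_\kappa$ for the first entry. The set of these triples is finite and does not depend on $j$.

A \emph{letter} of level $j$ is a pair $(a,\varrho)\in\{-b,\dots,b\}\times\Z/J$. There are $q_j=(2b+1)J$ letters, and we number them from $0$ to $q_j-1$. For $\kappa=(\ell,\nu,r)$ define
\[
R_{j,\kappa,(a,\varrho)}(t)=C_*\tau_j\,a\,b^{-r}\varphi_\nu(Nt-\varrho),\qquad
\mathsf a_{j,\kappa}(c)=\big(a_{\ell,\nu,r}(c),\ \ell\cdot c\bmod J\big).
\]
The $i$-th derivative of each of these functions is bounded by $C_i\tau_jN^i$. If $|Nx-c|\le2$, then $|\ell\cdot(Nx-c)|\le J/3$. Since also $N^{-\varepsilon E}\le\eta_j^{K+1}$, we obtain
\begin{equation}\label{eq:local}
\Big|S_j(x)-\sum_\kappa R_{j,\kappa,\mathsf a_{j,\kappa}(c)}(\ell_\kappa\cdot x)\Big|\le C\eta_j^{K+1}\qquad\text{for }|N_jx-c|\le2 .
\end{equation}

\medskip\noindent\emph{Step 3: The tables.}
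Put $h_j=P_j/(4Bq_j)$. As $q_j\le5JN_j^\varepsilon$ and $\sigma+\varepsilon<s$, for large $N_1$ we have
\begin{equation}\label{eq:h}
\frac1{N_j}\ge h_j\ge\frac{N_j^{-\sigma-\varepsilon}}{20BJ}\ge N_j^{-s},\qquad\text{and hence}\qquad\eta_j\le h_j^{K+2}.
\end{equation}
So section 4 applies. For all $\iota$ and $\kappa$ let $D_{\iota,\kappa}\in\Sk$ be given by Lemma \ref{lem:code}(3), where $d_j(c)$ is $4Bh_j$ times the number of the letter $\mathsf a_{j,\kappa}(c)$. Put
\[
Z(x)=\big(x,\ Y(x),\ (D_{\iota,\kappa}(x))_{\iota,\kappa}\big)\in\R^M,
\]
and write the points of $\R^M$ as $z=(x',y,(u_{\iota,\kappa}))$. Let $T_{j,\iota,\kappa}$ be the table of level $j$ and index $\iota$ whose entries are the functions $R_{j,\kappa,(a,\varrho)}$, and let $g_{j,\iota,\kappa,m}$ be its outer functions. Define
\[
F_j(z)=\sum_{\iota,\kappa}T_{j,\iota,\kappa}(u_{\iota,\kappa},\ y,\ \ell_\kappa\cdot x').
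\]
By (\ref{eq:eps}) and (\ref{eq:h}), the function $g_{j,\iota,\kappa,m}$ and its first derivatives are bounded by
\[
C\tau_j/h_j\le CN_j^{-(1-2\varepsilon)s+\sigma+\varepsilon}\le CN_j^{-\varepsilon}.
\]
Hence $g_{\iota,\kappa,m}=\sum_jg_{j,\iota,\kappa,m}$ is a Lipschitz $C^1$ function on $\R^2$, and
\begin{equation}\label{eq:mainpart}
\sum_jF_j(Z(x))=\sum_{\iota,\kappa,m}g_{\iota,\kappa,m}\big(D_{\iota,\kappa}(x)+m\cdot Y(x),\ \ell_\kappa\cdot x\big)
\end{equation}
belongs to $\Sk$.

\medskip\noindent\emph{Step 4: The remainder.}
Put $e_j(z)=S_j(x')-F_j(z)$, and suppose that $|z-Z(x)|\le\eta_j$ for some $x\in I^n$. If $\iota\in\On_j(x)$, then $|N_jx'-c_j(x,\iota)|\le2$. By Lemma \ref{lem:table}(2a) and (\ref{eq:local}), the terms of $F_j(z)$ with this index add up to $\omega_{j,\iota}(y)S_j(x')+O(\eta_j^{K+1})$. Parts (1) and (2b) of the same lemma now give
\[
|e_j|\le C\eta_j^{K+1}\qquad\text{on the closed $\eta_j$-neighbourhood of }Z(I^n).
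\]
On the other hand, (\ref{eq:band}) and the bounds on the outer functions give $\|\nabla^{K+1}e_j\|\le Ch_j^{-K-1}$. By Fact \ref{fct}(3) and (\ref{eq:h}), on the $(\eta_j/2)$-neighbourhood of $Z(I^n)$ we have
\[
|\nabla^re_j|\le C\eta_j^{K+1-r}h_j^{-K-1}\le Ch_j\eta_j^{K-r}\qquad(0\le r\le K).
\]
Choose a smooth function $\chi_j$, supported in this neighbourhood and equal to $1$ on $Z(I^n)$, with $\|\nabla^r\chi_j\|\le C\eta_j^{-r}$ for $r\le K$. By the Leibniz rule, all the derivatives of $\chi_je_j$ of order at most $K$ are bounded by $Ch_j$. Therefore $H=\sum_j\chi_je_j$ belongs to $C^K(\R^M)$, and
\[
f=\sum_jF_j\circ Z+H\circ Z .
\]
The first term is in $\Sk$ by (\ref{eq:mainpart}), and the second by Lemma \ref{lem:closure}.
\end{proof}

\section{Application}

In this section we draw some consequences of Theorem \ref{thm:main}. The first is the exact number of variables needed for a given smoothness.

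\begin{cor}
Let $n\ge3$ and $s>1$. The least $k\ge2$ such that every function in $\CC^s$ is a superposition of Lipschitz functions of $k$ variables is $\max\{2,\ \lfloor n/s\rfloor+1\}$.
\end{cor}

\begin{proof}
For $k<n$ apply Theorem \ref{thm:main}. For $k=n$ note that $n>n/s$ and that every function in $\CC^s$ is Lipschitz.
\end{proof}

The proof of Theorem \ref{thm:converse} also shows that three layers suffice.

\begin{cor}
Let $2\le k<n$ and $s>n/k$. There is $q=q(n,k,s)$ such that every $f\in\CC^s$ can be written as
\[
f=\sum_{i=1}^qg_i(u_i,v_i),\qquad g_i\in C^1(\R^2),
\]
where each $u_i$ and each $v_i$ is a sum of at most $q$ functions of the form
\[
G\Big(\sum_{p=1}^n\psi_{1,p}(x_p),\ \dots,\ \sum_{p=1}^n\psi_{k,p}(x_p)\Big)
\]
with $G$ and all the $\psi_{l,p}$ Lipschitz.
\end{cor}

\begin{proof}
The coordinates, the components of $Y$ and the functions $D$ of Lemma \ref{lem:code} have the displayed form. In (\ref{eq:mainpart}), and in our applications of Lemma \ref{lem:closure}, the outer functions are $C^1$ and their arguments are linear combinations of such functions. The sizes of all the index sets depend only on $n$, $k$ and $s$.
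\end{proof}

In the setting of Hilbert's problem, where $n=3$ and $k=2$, we obtain:

\begin{cor}
Let $0<\theta\le1$. Every function in $C^{1,\theta}(I^3)$ is a superposition of Lipschitz functions of two variables if and only if $\theta>1/2$.
\end{cor}

In particular every $C^2$ function on a compact box in $\R^3$ is such a superposition. This includes every continuous branch of simple real roots of Hilbert's equation $t^7+xt^3+yt^2+zt+1=0$ over such a box. Our inner functions are only Lipschitz, so these results do not address Kolmogorov's question on superpositions of $C^1$ functions, nor the algebraic form of Hilbert's problem (see [7]).

Our tables use their second variable in an essential way. Also, when $n/k$ is an integer, the function in Theorem \ref{thm:critical} is only known to lie in the Zygmund class. This leaves two questions.

\begin{problem}
Is every function in $\CC^s$ with $s>n$ a superposition of addition and Lipschitz functions of one variable? If $2\le k<n$ and $k$ divides $n$, is $C^{n/k}(I^n)\subset\Sk$?
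\end{problem}

\section*{References}

\begin{list}{}{\setlength{\leftmargin}{2.2em}\setlength{\labelwidth}{1.8em}\setlength{\itemsep}{0pt}}
\item[{[1]}] Hilbert, David. Mathematical problems. Bull. Amer. Math. Soc. 8 (1902): 437--479.
\item[{[2]}] Arnold, Vladimir. On functions of three variables. Dokl. Akad. Nauk SSSR 114 (1957): 679--681.
\item[{[3]}] Kolmogorov, Andrey. On the representation of continuous functions of many variables by superposition of continuous functions of one variable and addition. Dokl. Akad. Nauk SSSR 114 (1957): 953--956.
\item[{[4]}] Vitushkin, Anatoli. On Hilbert's thirteenth problem. Dokl. Akad. Nauk SSSR 95 (1954): 701--704.
\item[{[5]}] Tikhomirov, Vladimir. Kolmogorov's work on $\varepsilon$-entropy of functional classes and the superposition of functions. Russian Math. Surveys 18.5 (1963): 51--87.
\item[{[6]}] Lorentz, George. Approximation of Functions. New York: Holt, Rinehart and Winston, 1966.
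\item[{[7]}] Vitushkin, Anatoli. On Hilbert's thirteenth problem and related questions. Russian Math. Surveys 59.1 (2004): 11--25.
\item[{[8]}] Fridman, Buma. An improvement in the smoothness of the functions in A. N. Kolmogorov's theorem on superpositions. Dokl. Akad. Nauk SSSR 177 (1967): 1019--1022.
\item[{[9]}] Kahane, Jean-Pierre. Sur le th\'eor\`eme de superposition de Kolmogorov. J. Approx. Theory 13 (1975): 229--234.
\item[{[10]}] Vitushkin, Anatoli, and Gennadi Henkin. Linear superpositions of functions. Russian Math. Surveys 22.1 (1967): 77--125.
\item[{[11]}] Schmidt-Hieber, Johannes. The Kolmogorov--Arnold representation theorem revisited. arXiv:2007.15884.
\item[{[12]}] Lai, Ming-Jun, and Zhaiming Shen. The Kolmogorov superposition theorem can break the curse of dimensionality when approximating high dimensional functions. arXiv:2112.09963.
\item[{[13]}] Yarotsky, Dmitry, and Anton Zhevnerchuk. The phase diagram of approximation rates for deep neural networks. Advances in Neural Information Processing Systems 33 (2020).
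\item[{[14]}] Triebel, Hans. Theory of Function Spaces. Basel: Birkh\"auser, 1983.
\item[{[15]}] Evans, Lawrence, and Ronald Gariepy. Measure Theory and Fine Properties of Functions. Boca Raton: CRC Press, 1992.
\item[{[16]}] Pinkus, Allan. Ridge Functions. Cambridge: Cambridge University Press, 2015.
\end{list}

\end{document}
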